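\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cs}{$\mathrm C^\ast$}
\newcommand{\RA}{\mathcal A_{[0,1]}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem2}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{AF embeddable $\mathrm C^\ast$-algebras with prescribed primitive ideal space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I show that every second countable, locally compact, sober space is the primitive ideal space of an inductive limit of one-dimensional noncommutative CW complexes. Hence every separable \Cs-algebra has the same ideal lattice as an AF embeddable, nuclear \Cs-algebra of stable rank one. The spaces without locally closed points are exactly those realised by inductive limits of direct sums of Rørdam's purely infinite ASH-algebra.
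\end{abstract}

\maketitle

\section{Introduction}

The primitive ideal space is the most basic topological invariant of a \Cs-algebra. For a separable \Cs-algebra it is second countable, locally compact and sober.\footnote{Compact sets are not assumed to be Hausdorff. \emph{Locally compact} means that every point has a basis of compact neighbourhoods, and \emph{sober} means that every irreducible closed set is the closure of a unique point.} Kirchberg called spaces with these three properties \emph{Dini spaces}. His classification theorem \cite{Kir00}, reproved by Gabe \cite{GabeO2}, shows that this space is a complete invariant of separable, nuclear, stable, $\mathcal O_2$-stable \Cs-algebras.

The primitive ideal space also governs finiteness. Gabe \cite{GabeAF} proved that a separable, exact, traceless \Cs-algebra is AF embeddable if and only if it is stably finite, if and only if its primitive ideal space has no non-empty, compact, open subset. His proof embeds the algebra into Rørdam's purely infinite ASH-algebra $\RA$ \cite{Rordam}, whose ideal lattice is $[0,1]$. It is natural to ask what restrictions finiteness places on the ideal structure when traces are allowed.

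Only special cases have been understood. Bratteli and Elliott \cite{BE} showed that the primitive ideal spaces of AF algebras are the Dini spaces with a basis of compact, open sets. Totally ordered ideal lattices were studied by Mortensen \cite{Mortensen} and Rørdam \cite{Rordam}. Even without any finiteness requirement, Kirchberg and Rørdam asked whether every Dini space comes from a separable \Cs-algebra \cite[Question 1.1]{KR05}. The closest result that I know of is due to Harnisch and Kirchberg \cite{HK}. They proved that a Dini space comes from a separable, nuclear \Cs-algebra precisely when it receives a pseudo-open, pseudo-epimorphic map from a locally compact Polish space, and they left open whether such a map always exists. Ioffe and Kirchberg announced a positive answer for coherent Dini spaces \cite{Kir11}. The algebras in \cite{HK} are Cuntz--Pimsner algebras of bimodules with infinite multiplicity, so they are far from finite.

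I show that there are no restrictions at all: every Dini space comes from an approximately subhomogeneous (ASH) algebra with one-dimensional building blocks (Theorem \ref{t:A}). I also determine when the algebra can be chosen traceless (Theorem \ref{t:D}). This gives a version of Gabe's embedding theorem which preserves the entire ideal lattice (Corollary \ref{c:E}).

The general AF embedding problem and the Blackadar--Kirchberg problem \cite{BK}, surveyed in \cite{Schafhauser}, are not settled here.

\subsection{Strategy and the main results}

A \emph{one-dimensional NCCW complex} \cite{ELP}, or \emph{block} for short, is a \Cs-algebra of the form
\begin{equation}\label{eq:block}
\{(b,f)\in D_0\oplus C([0,1],D_1) : f(0)=\beta_0(b),\ f(1)=\beta_1(b)\}.
\end{equation}
Here $D_0$ and $D_1$ are finite dimensional \Cs-algebras, possibly zero, and $\beta_0,\beta_1\colon D_0\to D_1$ are $\ast$-homomorphisms, not necessarily unital. The spectrum of a block is a non-Hausdorff graph, in which one end of an edge may converge to several vertices at once.

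The proof uses this feature to encode covering relations. Suppose that the region of a Dini space represented by a vertex $s$ overlaps the regions represented by a set $T$ of other vertices. I attach an edge with the vertices $\{s\}\cup T$ at one end and the vertices $T$ at the other. As a point leaves the first region, the representation at $s$ slides along this edge and is absorbed by those at $T$. Finitely many such edges suffice, and at no stage does one need an intersection of compact sets to be compact, which is the property that fails in non-coherent spaces.

The overall scheme, a local factorisation followed by an approximate intertwining, is borrowed from Effros, Handelman and Shen \cite{EHS} and from Elliott \cite{Elliott}. No classification theorem enters the proof of the main result.

\begin{theorem}\label{t:A}
Let $X$ be a topological space. The following are equivalent.
\begin{itemize}
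\item[$(i)$] $X\cong\Prim A$ for a separable \Cs-algebra $A$;
\item[$(ii)$] $X$ is second countable, locally compact and sober;
\item[$(iii)$] $X\cong \Prim A$ for an inductive limit $A$ of a sequence of one-dimensional NCCW complexes.
\end{itemize}
If $X$ is in addition compact, then $A$ in $(iii)$ can be chosen unital.
\end{theorem}

Theorem \ref{t:A} is proved in Section \ref{s:A}. It cannot be improved by using homogeneous building blocks, see Remark \ref{r:AH}. The next two corollaries are proved in Section \ref{s:cor}.

\begin{corollary}\label{c:B}
For every separable \Cs-algebra $B$ there is a separable, nuclear \Cs-algebra $A$ of stable rank one such that $\Prim A\cong\Prim B$ and every quotient of $A$ is AF embeddable.
\end{corollary}

\begin{corollary}\label{c:C}
Every separable, nuclear, stable, $\mathcal O_2$-stable \Cs-algebra is isomorphic to $A\otimes\mathcal O_2\otimes\mathbb K$, where $A$ is an inductive limit of one-dimensional NCCW complexes. The isomorphism classes of these algebras correspond bijectively, via $\Prim$, to the homeomorphism classes of Dini spaces. Every separable, exact \Cs-algebra embeds into one of them by a map inducing an isomorphism of ideal lattices.
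\end{corollary}

In the traceless case there is an obstruction. A point is \emph{locally closed} if it is open in its closure; in a primitive ideal space such points correspond to simple subquotients. This condition appears in the work of Bosa, Gabe, Sims and White on decomposition rank \cite{BGSW}. In the absence of locally closed points, Rørdam's algebra plays the role that matrix algebras play for AF algebras.

\begin{theorem}\label{t:D}
Let $X$ be a Dini space. The following are equivalent.
\begin{itemize}
\item[$(i)$] $X$ has no locally closed points;
\item[$(ii)$] $X\cong\Prim A$ for an inductive limit $A$ of a sequence of finite direct sums of copies of $\RA$;
\item[$(iii)$] $X\cong\Prim A$ for a separable, exact, traceless \Cs-algebra $A$ all of whose quotients are stably finite.
\end{itemize}
\end{theorem}

An \emph{AH$_0$-algebra} is an inductive limit of finite direct sums of algebras $C_0(Y,M_k)$, with $Y$ locally compact and Hausdorff. Kirchberg and Rørdam asked whether a separable, nuclear, stable, $\mathcal O_\infty$-stable \Cs-algebra with projectionless quotients is an AH$_0$-algebra \cite[Question 1.2]{KR05}. The last corollary includes a positive answer in the $\mathcal O_2$-stable case. It is proved together with Theorem \ref{t:D} in Section \ref{s:D}.

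\begin{corollary}\label{c:E}
Let $B$ be a separable, exact \Cs-algebra. The following are equivalent.
\begin{itemize}
\item[$(i)$] $\Prim B$ has no locally closed points;
\item[$(ii)$] $B$ embeds into a separable, traceless AH$_0$-algebra by a map inducing an isomorphism of ideal lattices.
\end{itemize}
If $B$ is nuclear, stable and $\mathcal O_2$-stable, these are also equivalent to each of the following.
\begin{itemize}
\item[$(iii)$] $B$ is an inductive limit of finite direct sums of copies of $\RA$;
\item[$(iv)$] $B$ is an AH$_0$-algebra;
\item[$(v)$] no quotient of $B$ contains a non-zero projection.
\end{itemize}
\end{corollary}

\section{Proof of Theorem \ref{t:A}}\label{s:A}

Fix a Dini space $X$. For open sets, write $V\Subset U$ if every open cover of $U$ has a finite subfamily covering $V$. This relation is preserved by finite unions, by shrinking $V$ and by enlarging $U$. Since $X$ is locally compact, its open sets form a continuous lattice \cite{GHKLMS}. That is, every open set $U$ is the union of the open sets $V\Subset U$. It follows that whenever $V\Subset U$, there is an open set $V'$ with $V\Subset V'\Subset U$.

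Following the terminology of \cite{Kir06}, a bounded function $f\colon X\to[0,\infty)$ is a \emph{Dini function} if $\{f>t\}$ is open for all $t\geq0$ and
\[
\{f>t\}\Subset\{f>s\}\qquad\text{whenever } 0\leq s<t .
\]
For a closed set $F\subseteq X$, put $f(F)=\sup_{x\in F}f(x)$, with $f(\emptyset)=0$. By lower semicontinuity, the supremum of $f$ over any set equals its supremum over the closure of that set. The following facts are standard, and I include the short proofs.

\begin{lemma}\label{l:dini}
\begin{itemize}
\item[$(a)$] Finite maxima of Dini functions are Dini. If $f\colon X\to[0,1]$ is Dini and $k\colon[0,1]\to[0,\infty)$ is continuous and non-decreasing with $k(0)=0$, then $k\circ f$ is Dini.
\item[$(b)$] If $V\Subset U$, there is a Dini function $g\colon X\to[0,1]$ which equals $1$ on $V$ and vanishes outside $U$.
\item[$(c)$] There is a sequence of Dini functions $f_i\colon X\to[0,1]$ such that, for closed sets $F\not\subseteq F'$, some $i$ satisfies $f_i(F)=1$ and $f_i(F')=0$.
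\item[$(d)$] For any sequence $(F_n)$ of closed sets and any free ultrafilter $\omega$ on $\mathbb N$, there is a closed set $F$ with $f(F)=\lim_{n\to\omega} f(F_n)$ for every Dini function $f$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ The first claim is clear. For the second, $\{k\circ f>r\}$ is empty if $r\geq k(1)$. For $0\leq r<k(1)$ it equals $\{f>\theta(r)\}$, where $\theta(r)=\max k^{-1}(\{r\})$ is strictly increasing in $r$.

$(b)$ By interpolation, choose open sets $U_r$ for the dyadic rationals $r\in[0,1]$, with $U_0=U$, $U_1=V$ and $U_{r'}\Subset U_r$ for $r<r'$. Put $g(x)=\sup(\{0\}\cup\{r:x\in U_r\})$. Then $\{g>t\}=\bigcup_{r>t}U_r$ is open. If $s<r<r'<t<1$, then $\{g>t\}\subseteq U_{r'}\Subset U_r\subseteq\{g>s\}$.

$(c)$ Apply $(b)$ to all pairs $V\Subset U$ from a countable basis.

$(d)$ Let $X\setminus F$ be the union of the open sets which miss $F_n$ for $\omega$-almost all $n$. If $f(F)>t\geq0$, then $\{f>t\}$ meets $F$, so it meets almost all $F_n$. If $f(F)=s<t$, then $\{f>t\}\Subset\{f>s\}\subseteq X\setminus F$, so $\{f>t\}$ misses almost all $F_n$.
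\end{proof}

It is convenient to describe ideals by \Cs-seminorms. A \Cs-seminorm $M$ on a \Cs-algebra $A$ is the quotient norm for its kernel. It is the supremum of the seminorms $\|\pi(\cdot)\|$ over the irreducible representations $\pi$ which it \emph{dominates}, meaning that $\|\pi(\cdot)\|\leq M$. In particular, taking kernels is an order reversing bijection from the \Cs-seminorms onto the ideal lattice $\mathcal I(A)$.

\begin{definition}
An \emph{$X$-seminorm} on $A$ is a family $N=(N_x)_{x\in X}$ of \Cs-seminorms such that $x\mapsto N_x(a)$ is a Dini function for every $a\in A$. For a closed set $F$, put $N_F=\sup_{x\in F}N_x$.

Let $G\subseteq A$ be finite and let $\epsilon>0$. A \emph{$(G,\epsilon)$-refinement} of $(A,N)$ consists of a \Cs-algebra $A'$, an $X$-seminorm $N'$ on $A'$ and a $\ast$-homomorphism $\phi\colon A\to A'$ such that
\begin{itemize}
\item[(R1)] $|N'_x(\phi(a))-N_x(a)|\leq\epsilon$ for all $x\in X$ and $a\in G$;
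\item[(R2)] for every irreducible representation $\pi$ of $A'$ there is a closed set $F\subseteq X$ with $\big|\|\pi(\phi(a))\|-N_F(a)\big|\leq\epsilon$ for all $a\in G$.
\end{itemize}
\end{definition}

By taking suprema, (R1) also holds with closed sets in place of points. By taking closures of unions, (R2) also holds with an arbitrary \Cs-seminorm on $A'$ in place of $\|\pi(\cdot)\|$.

\begin{proposition}\label{p:limit}
Let $\mathcal C$ be a class of separable \Cs-algebras. Suppose that for every $A\in\mathcal C$, every $X$-seminorm on $A\oplus C_0((0,1])$ admits a $(G,\epsilon)$-refinement with algebra in $\mathcal C$, for all $G$ and $\epsilon$. Let $A_1\in\mathcal C$ carry an $X$-seminorm $N^1$. Then there is a sequence $A_1\to A_2\to\cdots$ in $\mathcal C$ whose inductive limit $A$ satisfies $\Prim A\cong X$.

If $p\in A_1$ is a projection with $N^1_x(p)=1$ for all $x$, the sequence can be chosen so that the image of $p$ is full in $A$.
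\end{proposition}

\begin{proof}
Put $\epsilon_n=2^{-n-1}$. Enumerate the functions from Lemma \ref{l:dini}$(c)$ as $(f_n)$, repeating each infinitely often. Let $G_1=\{p\}$ if $p$ is given, and $G_1=\emptyset$ otherwise.

Suppose that $A_n$, $N^n$ and a finite set $G_n\subseteq A_n$ have been constructed. By Lemma \ref{l:dini}$(a)$,
\[
(a,h)\mapsto\max\Big\{N^n_x(a),\ \sup_{0<t\leq f_n(x)}|h(t)|\Big\}
\]
defines an $X$-seminorm on $A_n\oplus C_0((0,1])$. Let $\iota(t)=t$, and choose a refinement $(A_{n+1},N^{n+1},\psi_n)$ for the set $(G_n\oplus0)\cup\{(0,\iota)\}$ and the tolerance $\epsilon_n$, with $A_{n+1}\in\mathcal C$. Put $\phi_n=\psi_n(\cdot,0)$ and $b_{n+1}=\psi_n(0,\iota)$. Then $(A_{n+1},N^{n+1},\phi_n)$ is a $(G_n,\epsilon_n)$-refinement of $(A_n,N^n)$, and
\begin{equation}\label{eq:sep}
|N^{n+1}_F(b_{n+1})-f_n(F)|\leq\epsilon_n\qquad\text{for all closed } F.
\end{equation}
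Fix a dense sequence in $A_{n+1}$. Let $G_{n+1}$ consist of $\phi_n(G_n)$, the element $b_{n+1}$, and the images of the first $n$ terms of the dense sequences fixed in $A_1,\dots,A_{n+1}$.

Let $\phi_{n,m}\colon A_m\to A_n$ and $\phi_{\infty,m}\colon A_m\to A$ be the canonical maps. For $a\in A_m$ the limit
\[
N_F(\phi_{\infty,m}(a)):=\lim_{n\to\infty}N^n_F(\phi_{n,m}(a))
\]
exists. This follows from (R1) for $a$ in the chosen dense sequence, and then in general because \Cs-seminorms are contractive. The limit is at most $\|\phi_{\infty,m}(a)\|$, so it defines a \Cs-seminorm $N_F$ on $A$. One has $N_{F\cup F'}=\max\{N_F,N_{F'}\}$, and
\begin{equation}\label{eq:tail}
|N_F(\phi_{\infty,n}(a))-N^n_F(a)|\leq2\epsilon_n\qquad(a\in G_n).
\end{equation}

If $N_F=N_{F'}$, then \eqref{eq:sep} and \eqref{eq:tail} give $|f_n(F)-f_n(F')|\leq4\epsilon_n$ for all $n$. As each function is repeated infinitely often, $F=F'$.

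Now let $M$ be any \Cs-seminorm on $A$. Apply (R2) to $M\circ\phi_{\infty,n+1}$. Together with \eqref{eq:tail}, this gives closed sets $F_n$ with $|M(c)-N_{F_n}(c)|\leq3\epsilon_n$ for $c\in\phi_{\infty,n}(G_n)$. The sets $\phi_{\infty,n}(G_n)$ increase and have dense union, so $N_{F_n}\to M$ pointwise. Choose $F$ as in Lemma \ref{l:dini}$(d)$. For $a\in G_k$ one has $N^k_F(a)=\lim_{n\to\omega} N^k_{F_n}(a)$, so \eqref{eq:tail} gives
\[
|N_F(c)-M(c)|\leq4\epsilon_k\qquad(c\in\phi_{\infty,k}(G_k)).
\]
Letting $k\to\infty$ yields $M=N_F$.

Thus $F\mapsto N_F$ is a bijection from the closed subsets of $X$ onto the \Cs-seminorms on $A$. It preserves binary joins, so it is an order isomorphism. Hence $X$ and $\Prim A$ have isomorphic lattices of open sets. Both spaces are sober, so they are homeomorphic.

Finally, \eqref{eq:tail} gives $N_F(\phi_{\infty,1}(p))\geq1/2$ for every non-empty $F$. So $\phi_{\infty,1}(p)$ lies in no proper ideal.
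\end{proof}

Refinements will be built from finitely many points of $X$, chosen as follows.

\begin{lemma}\label{l:cover}
Let $N$ be an $X$-seminorm on $A$, let $G\subseteq A$ be finite and let $\delta>0$. For $x\in X$ consider the open neighbourhood
\[
O_x=\{y\in X: N_y(a)>N_x(a)-\delta\text{ for all }a\in G\}.
\]
There are a finite set $W$, points $x_w\in X$ with $N_{x_w}\neq0$, and open sets $U_w\Subset O_{x_w}$ for $w\in W$, with the following property. Put
\[
T(y)=\{w\in W:y\in U_w\},\qquad M_T=\max_{w\in T}N_{x_w}\quad(T\subseteq W),
\]
where $M_\emptyset=0$. Then
\begin{equation}\label{eq:cover}
N_y(a)-2\delta\leq M_{T(y)}(a)\leq N_y(a)+\delta\qquad(y\in X,\ a\in G).
\end{equation}
\end{lemma}

\begin{proof}
Let $a\in G$ and let $j$ be an integer with $1\leq j\leq\|a\|/\delta$. The set $Y_j=\{x:N_x(a)>j\delta\}$ is covered by the open sets $U$ such that $U\Subset O_x$ for some $x\in Y_j$. Since $Y_{j+1}\Subset Y_j$, finitely many of them cover $Y_{j+1}$. Let $(x_w,U_w)_{w\in W}$ list the pairs $(x,U)$ obtained in this way for all $a$ and $j$.

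The upper bound in \eqref{eq:cover} holds because $U_w\subseteq O_{x_w}$. The lower bound is trivial if $N_y(a)\leq2\delta$. Otherwise choose $j\geq1$ with $(j+1)\delta<N_y(a)\leq(j+2)\delta$. Then some $w\in T(y)$ has $N_{x_w}(a)>j\delta\geq N_y(a)-2\delta$.
\end{proof}

Note that $M_T=N_F$, where $F$ is the closure of $\{x_w:w\in T\}$.

Consider now a block $A$ as in \eqref{eq:block}. Index the simple summands of $D_0$ by a set $V$ of \emph{vertices}, and those of $D_1$ by a set $E$ of \emph{edges}. Write $\pi_v$ and $\pi_{e,t}$ for the corresponding evaluations, where $t\in[0,1]$. Up to equivalence, the irreducible representations of $A$ are the $\pi_v$ and the $\pi_{e,t}$ with $0<t<1$.

Identify each $v\in V$ with a basis vector of $\mathbb Z^V$. For $c\in\mathbb Z_{\geq0}^V$, put $\pi_c=\bigoplus_v\pi_v^{\oplus c_v}$. A finite dimensional representation \emph{has type $c$} if it is unitarily equivalent to the direct sum of $\pi_c$ and a zero representation. For $i=0,1$, let $\partial_ie$ denote the type of $\pi_{e,i}$. The seminorm $\|\pi_c(\cdot)\|$ depends only on the support of $c$.

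Given a \Cs-seminorm $M$ on $A$, let $V_0(M)$ be the set of vertices $v$ such that $M$ dominates $\pi_v$. Let $E(M)$ be the set of edges $e$ such that $M$ dominates $\pi_{e,t}$ for some $0<t<1$. Put
\[
c(M)=\sum_{v\in V_0(M)}v+\sum_{e\in E(M)}(\partial_0e+\partial_1e),\qquad V(M)=\supp c(M).
\]
Since primitive ideals are prime,
\begin{equation}\label{eq:union}
V(\max\{M,M'\})=V(M)\cup V(M').
\end{equation}
Finally, let $1_v\in D_0$ be the unit of the summand $v$, and define
\[
a_v=\big(1_v,\ t\mapsto(1-t)\beta_0(1_v)+t\beta_1(1_v)\big)\in A .
\]

\begin{lemma}\label{l:slide}
Let $A$ be a block, let $G\subseteq A$ be finite, and let $\eta>0$ satisfy
\begin{equation}\label{eq:short}
\|\pi_{e,s}(a)-\pi_{e,t}(a)\|\leq\eta\qquad(a\in G,\ e\in E,\ s,t\in[0,1]).
\end{equation}
Let $M$ and $M'$ be \Cs-seminorms on $A$.
\begin{itemize}
\item[$(a)$] If $\supp c=V(M)$, then $\big|\|\pi_c(a)\|-M(a)\big|\leq\eta$ for $a\in G$.
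\item[$(b)$] Suppose that $M\neq0$ and that $M(a_v)<M'(a_v)+\frac12$ for all $v\in V$. Then there is a continuous path $(\sigma_t)_{t\in[0,1]}$ of representations of $A$ on a non-zero, finite dimensional space such that $\sigma_0$ has type $c(M)$, the type of $\sigma_1$ is supported in $V(M')$, and $\|\sigma_t(a)\|\leq M(a)+\eta$ for all $t$ and all $a\in G$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ The number $\|\pi_c(a)\|$ is the maximum of the numbers $\|\pi_v(a)\|$ for $v\in V_0(M)$ and $\|\pi_{e,i}(a)\|$ for $e\in E(M)$, $i=0,1$. The number $M(a)$ is the supremum of $\|\pi(a)\|$ over the irreducible representations dominated by $M$. Compare the two using \eqref{eq:short}.

$(b)$ An irreducible representation which does not vanish on $a_v$ is either $\pi_v$, or is $\pi_{e,t}$ with $v\in\supp(\partial_0e+\partial_1e)$. So $M'(a_v)>0$ implies $v\in V(M')$. By hypothesis it follows that
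\[
M(a_v)\geq\tfrac12\quad\Longrightarrow\quad v\in V(M').
\]
In particular, $V_0(M)\subseteq V(M')$.

Let $e\in E(M)$ and choose $0<t<1$ such that $M$ dominates $\pi_{e,t}$. Choose $i(e)\in\{0,1\}$ with $|t-i(e)|\leq\frac12$. For $v\in\supp\partial_{i(e)}e$, the operator $\pi_{e,t}(a_v)$ dominates $\frac12$ times a non-zero projection, so $M(a_v)\geq\frac12$. Hence $\partial_{i(e)}e$ is supported in $V(M')$. Let $\gamma_e$ be the linear path from $1-i(e)$ to $i(e)$, and put
\[
\sigma_t=\bigoplus_{v\in V_0(M)}\pi_v\ \oplus\bigoplus_{e\in E(M)}\big(\pi_{e,i(e)}\oplus\pi_{e,\gamma_e(t)}\big).
\]
The endpoints have the required types, and the norm estimate follows from \eqref{eq:short}.
\end{proof}

The next proposition is the core of the argument.

\begin{proposition}\label{p:refine}
Let $N$ be an $X$-seminorm on a block $A$. For every finite set $G\subseteq A$ and every $\epsilon>0$, there is a $(G,\epsilon)$-refinement $(A',N',\phi)$ in which $A'$ is a block.
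\end{proposition}

\begin{proof}
Put $\eta=\epsilon/5$ and $\delta=\min\{\eta,1/8\}$. Cutting every edge at the points $j/m$, and declaring the evaluations at these points to be new vertices, presents $A$ as a block in a new way. Taking $m$ large, I may therefore assume \eqref{eq:short}.

Apply Lemma \ref{l:cover} to $G'=G\cup\{a_v:v\in V\}$ and $\delta$, and keep its notation. Put $V_w=V(N_{x_w})$ and $u_w=\sum_{v\in V_w}v$.

\medskip
\emph{Step 1: The edges of $A'$.} Let $P$ be the finite set of pairs $p=(s,T)$, with $s\in W$ and $T\subseteq W$, such that
\begin{equation}\label{eq:adm}
N_{x_s}(a)\leq M_T(a)+3\delta\qquad(a\in G').
\end{equation}
Put $U_T=\bigcap_{w\in T}U_w$, with $U_\emptyset=X$. If $y\in O_{x_s}$, then $(s,T(y))\in P$ by \eqref{eq:cover}. Hence
\[
U_s\Subset O_{x_s}\subseteq\bigcup_{T\,:\,(s,T)\in P}U_T .
\]
Each $U_T$ is the union of the open sets compactly contained in it. So there are open sets $\Omega_{(s,T)}\Subset U_T$, possibly empty, such that $U_s\subseteq\bigcup_T\Omega_{(s,T)}$. Lemma \ref{l:dini}$(b)$ now provides Dini functions $g_p\colon X\to[0,1]$, for $p\in P$, such that
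\begin{align}
&\text{if } g_{(s,T)}(y)>0,\text{ then }T\subseteq T(y);\label{eq:g1}\\
&\text{if } w\in T(y),\text{ then } g_{(w,T')}(y)=1\text{ for some }(w,T')\in P.\label{eq:g2}
\end{align}

\medskip
\emph{Step 2: Paths of representations.} Let $p=(s,T)\in P$. Since $3\delta<1/2$, Lemma \ref{l:slide}$(b)$ applies to $M=N_{x_s}$ and $M'=M_T$. It gives a path $\sigma^p_t$. By \eqref{eq:union}, the type of $\sigma^p_1$ can be written as $\sum_{w\in T}c_{p,w}$, where $c_{p,w}\geq0$ is supported in $V_w$. Put
\[
\tau^p_t=\sigma^p_t\oplus\bigoplus_{w\in T}\pi_{u_w}.
\]
The types of $\tau^p_0$ and $\tau^p_1$ are, respectively,
\begin{equation}\label{eq:types}
c(N_{x_s})+\sum_{w\in T}u_w\qquad\text{and}\qquad\sum_{w\in T}(c_{p,w}+u_w).
\end{equation}
The term $c(N_{x_s})$ has support exactly $V_s$, and the terms indexed by $w$ have support exactly $V_w$. By Lemma \ref{l:slide} and \eqref{eq:adm}, for all $a\in G$ and $t\in[0,1]$,
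\begin{gather}
M_T(a)-\eta\leq\|\tau^p_t(a)\|\leq M_T(a)+3\delta+\eta,\label{eq:tau}\\
\|\tau^p_0(a)\|\geq N_{x_s}(a)-\eta.\label{eq:tau0}
\end{gather}

\medskip
\emph{Step 3: The vertices of $A'$.} The multiplicities in \eqref{eq:types} vary with $p$. To accommodate all of them, each $w\in W$ will contribute several vertices.

Write $|d|$ for the sum of the coordinates of a vector $d$. Choose an integer $R\geq1$ which exceeds $|d|$ for each of the finitely many terms $d$ occurring in \eqref{eq:types}, as $p$ ranges over $P$. Put
\[
r_{w,v}=Rv+u_w\qquad(w\in W,\ v\in V_w).
\]
Each $r_{w,v}$ has support $V_w$. If $d\in\mathbb Z_{\geq0}^V$ has support $V_w$ and $|d|<R$, then a direct computation gives
\[
\sum_{v\in V_w}\big((R+|V_w|)d_v-|d|\big)\,r_{w,v}=R(R+|V_w|)\,d ,
\]
and all the coefficients on the left are strictly positive integers.

Replace each $\tau^p_t$ by the direct sum of $R\prod_{w\in W}(R+|V_w|)$ copies of itself, and denote the underlying space by $H_p$. This does not affect \eqref{eq:tau} or \eqref{eq:tau0}. The type of $\tau^p_0$ is now a non-negative integer combination of the vectors $r_{w,v}$, in which every $r_{s,v}$ with $v\in V_s$ occurs. The type of $\tau^p_1$ is a non-negative integer combination of the vectors $r_{w,v}$ with $w\in T$.

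Let $H_{w,v}$ be the space of $\pi_{r_{w,v}}$, and put
\[
D_0'=\bigoplus_{w\in W}\bigoplus_{v\in V_w}B(H_{w,v}),\qquad \rho=\bigoplus_{w,v}\pi_{r_{w,v}}\colon A\to D_0' .
\]
The combinations just described give $\ast$-homomorphisms $\beta_{p,i}\colon D_0'\to B(H_p)$ with $\beta_{p,i}\circ\rho=\tau^p_i$ for $i=0,1$. Explicitly, repeat each summand of $D_0'$ with the corresponding multiplicity, add a zero block, and conjugate by a unitary. For $b\in D_0'$, write $\|b\|_w=\max_{v\in V_w}\|b_{w,v}\|$, with empty maxima equal to $0$. Then, for $p=(s,T)$,
\begin{equation}\label{eq:ends}
\|\beta_{p,0}(b)\|\geq\|b\|_s,\qquad\|\beta_{p,1}(b)\|\leq\max_{w\in T}\|b\|_w .
\end{equation}

Let $A'$ be the block defined by $D_0'$, by $D_1'=\bigoplus_{p\in P}B(H_p)$, and by the maps $\bigoplus_p\beta_{p,i}$. Define a $\ast$-homomorphism $\phi\colon A\to A'$ by
\[
\phi(a)=\big(\rho(a),\ (t\mapsto\tau^p_t(a))_{p\in P}\big).
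\]
The irreducible representations of $A'$ pull back under $\phi$ to the representations $\pi_{r_{w,v}}$ and $\tau^p_t$. So (R2) follows from Lemma \ref{l:slide}$(a)$ and \eqref{eq:tau}.

\medskip
\emph{Step 4: The $X$-seminorm on $A'$.} For $y\in X$ and $z=(b,(f_p)_{p\in P})\in A'$, put
\[
N'_y(z)=\max\big\{\|f_p(t)\| : p\in P,\ g_p(y)>0,\ 1-g_p(y)\leq t\leq1\big\}.
\]
Each $N'_y$ is a \Cs-seminorm. Fix $z$. I show that $y\mapsto N'_y(z)$ is a Dini function.

The function $h_p(\theta)=\max_{1-\theta\leq t\leq1}\|f_p(t)\|$ is continuous and non-decreasing on $[0,1]$. For $r\geq0$, the set $Y(r)=\{y:N'_y(z)>r\}$ is the union over $p\in P$ of the sets
\[
Y_p(r)=\{y:g_p(y)>0\text{ and }h_p(g_p(y))>r\}.
\]
If $h_p(0)>r$, then $Y_p(r)=\{g_p>0\}$. If $h_p(0)\leq r$, then $Y_p(r)=\{k\circ g_p>0\}$, where $k=\max\{h_p-r,0\}$, and $k\circ g_p$ is Dini by Lemma \ref{l:dini}$(a)$. In both cases $Y_p(r)$ is open.

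It remains to show that $Y_p(r')\Subset Y(r)$ for $r'>r$ and $p=(s,T)\in P$. If $h_p(0)\leq r$, then with $k$ as above,
\[
Y_p(r')=\{k\circ g_p>r'-r\}\Subset\{k\circ g_p>0\}\subseteq Y(r).
\]
Suppose instead that $h_p(0)>r$. Since $h_p(0)=\|\beta_{p,1}(b)\|$, there is by \eqref{eq:ends} some $w\in T$ with $\|b\|_w>r$. By \eqref{eq:g1} and \eqref{eq:g2},
\[
Y_p(r')\subseteq\{g_p>0\}\subseteq\bigcup_{p'=(w,T')\in P}\{g_{p'}=1\}.
\]
For each such $p'$, \eqref{eq:ends} gives $h_{p'}(1)\geq\|\beta_{p',0}(b)\|\geq\|b\|_w>r$. So $h_{p'}(\theta)>r$ for some $0<\theta<1$, and
\[
\{g_{p'}=1\}\subseteq\{g_{p'}>\tfrac{1+\theta}2\}\Subset\{g_{p'}>\theta\}\subseteq Y(r).
\]
Taking the finite union over $p'$ gives $Y_p(r')\Subset Y(r)$. Hence $N'$ is an $X$-seminorm.

\medskip
\emph{Step 5: Condition} (R1). Let $y\in X$ and $a\in G$. If $g_{(s,T)}(y)>0$, then $M_T\leq M_{T(y)}$ by \eqref{eq:g1}. So \eqref{eq:tau} and \eqref{eq:cover} give
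\[
N'_y(\phi(a))\leq N_y(a)+4\delta+\eta .
\]
If $w\in T(y)$, then \eqref{eq:g2} and \eqref{eq:tau0} give $N'_y(\phi(a))\geq N_{x_w}(a)-\eta$. Hence
\[
N'_y(\phi(a))\geq M_{T(y)}(a)-\eta\geq N_y(a)-2\delta-\eta .
\]
Since $4\delta+\eta\leq\epsilon$, this proves (R1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
$(iii)\Rightarrow(i)$ is trivial, and $(i)\Rightarrow(ii)$ is classical, see \cite[Sections 4.3 and 4.4]{Pedersen}.

$(ii)\Rightarrow(iii)$: The algebra $C_0((0,1])$ is a block, and finite direct sums of blocks are blocks. By Proposition \ref{p:refine}, the class of blocks satisfies the hypothesis of Proposition \ref{p:limit}. Apply the latter with $A_1=0$.

If $X$ is compact, then constant functions are Dini. Start instead with $A_1=\mathbb C$, $N^1_x=|\cdot|$ and $p=1$. Let $p_n\in A_n$ and $p_\infty\in A$ be the images of $p$. As $p_\infty$ is full, the unital algebra $p_\infty Ap_\infty=\varinjlim p_nA_np_n$ has primitive ideal space $X$. Each $p_nA_np_n$ is a block, because a continuous path of projections in a matrix algebra can be made constant by conjugating with a continuous path of unitaries.
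\end{proof}

\begin{remark}\label{r:AH}
Building blocks with non-Hausdorff spectrum are unavoidable. Let $X$ be the interval $[0,1]$ with the point $0$ doubled. It is the union of two compact, open copies $U_1,U_2$ of $[0,1]$. Their intersection $(0,1]$ has no non-empty, compact, open subset. Suppose that $X=\Prim A$, where $A$ is an inductive limit of \Cs-algebras $A_n$ with Hausdorff primitive ideal spaces. Passing to quotients, assume $A_n\subseteq A$. Let $I_j$ be the ideal corresponding to $U_j$, and call an ideal compact if the corresponding open set is compact.

By compactness, $I_j$ is generated by $(a-\epsilon)_+$ for some $\epsilon>0$ and some positive $a\in I_j\cap\bigcup_nA_n$. For large $n$, the ideal $J_{j,n}$ of $A_n$ generated by $(a-\epsilon)_+$ contains $(a-\epsilon/2)_+$, and is therefore compact. Since $\Prim A_n$ is Hausdorff, $J_{1,n}\cap J_{2,n}$ is compact too. It generates a compact ideal of $A$ inside $I_1\cap I_2$, so it is zero. As this holds for all large $n$, one gets $I_1I_2=0$, a contradiction.
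\end{remark}

\section{Proof of Corollaries \ref{c:B} and \ref{c:C}}\label{s:cor}

A map between ideal lattices is a \emph{$Cu$-morphism} if it preserves all suprema and the relation $\Subset$. A $\ast$-homomorphism $\phi\colon A\to B$ induces the $Cu$-morphism $\mathcal I(\phi)\colon I\mapsto\overline{B\phi(I)B}$. I will use the following two results. Both originate with Kirchberg \cite{Kir00} and are proved in this form in \cite{GabeO2}.

\begin{theorem2}[Kirchberg, Gabe]\label{t:KG}
\begin{itemize}
\item[$(a)$] Let $A$ be separable and exact, and let $B$ be separable, nuclear and $\mathcal O_\infty$-stable. Then every $Cu$-morphism $\mathcal I(A)\to\mathcal I(B)$ is induced by a $\ast$-homomorphism $A\to B$.
\item[$(b)$] Two separable, nuclear, stable, $\mathcal O_2$-stable \Cs-algebras with homeomorphic primitive ideal spaces are isomorphic.
\end{itemize}
\end{theorem2}

\begin{proof}[Proof of Corollary \ref{c:B}]
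Let $A$ be given by Theorem \ref{t:A} for $X=\Prim B$. Blocks are nuclear and have stable rank one, see for instance \cite{Robert}, and both properties pass to inductive limits. Every quotient of $A$ is an inductive limit of separable, subhomogeneous \Cs-algebras. It is therefore AF embeddable by \cite[Proposition 4.1]{Rordam}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:C}]
For a Dini space $X$, let $A_X$ be given by Theorem \ref{t:A}. Since $\mathcal O_2\otimes\mathbb K$ is simple and nuclear, the algebra $B_X=A_X\otimes\mathcal O_2\otimes\mathbb K$ has primitive ideal space $X$. The first two assertions now follow from Theorem \ref{t:KG}$(b)$.

If $B$ is separable and exact, take $X=\Prim B$. The resulting order isomorphism $\mathcal I(B)\to\mathcal I(B_X)$ is a $Cu$-morphism. By Theorem \ref{t:KG}$(a)$ it is induced by a $\ast$-homomorphism, which is necessarily injective.
\end{proof}

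\section{Proof of Theorem \ref{t:D} and Corollary \ref{c:E}}\label{s:D}

Rørdam's algebra $\RA$ is an inductive limit of the algebras $C_0([0,1),M_{2^k})$. It is separable, nuclear and $\mathcal O_\infty$-stable, and its ideal lattice is order isomorphic to $[0,1]$ \cite{Rordam}. It is moreover $\mathcal O_2$-stable \cite[Section 6]{KR05}.

List its ideals in decreasing order as $(J_t)_{t\in[0,1]}$, with $J_0=\RA$ and $J_1=0$, and let $\nu_t$ be the \Cs-seminorm with kernel $J_t$. For $0<t\leq1$ one has $J_t=\bigcap_{s<t}J_s$, and for $0\leq t<1$ one has $J_t=\overline{\bigcup_{s>t}J_s}$. So for each $b\in\RA$, the function $t\mapsto\nu_t(b)$ is continuous and non-decreasing, and it vanishes at $0$.

The idea of passing from an arc in the ideal lattice to a $\ast$-homomorphism into $\RA$ is Gabe's \cite{GabeAF}. Here one such arc is needed below every point.

\begin{lemma}\label{l:arc}
Let $X$ be a Dini space without locally closed points, and let $x\in X$. There is an increasing family $(F(t))_{t\in[0,1]}$ of closed sets, with $F(0)=\emptyset$ and $F(1)=\overline{\{x\}}$, such that $t\mapsto f(F(t))$ is continuous for every Dini function $f$.
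\end{lemma}

\begin{proof}
Let $\mathcal K$ be a maximal chain of closed subsets of $\overline{\{x\}}$. By maximality, $\mathcal K$ contains $\emptyset$ and $\overline{\{x\}}$. It also contains $\bigcap\mathcal S$ and $\overline{\bigcup\mathcal S}$ for every non-empty $\mathcal S\subseteq\mathcal K$. For a Dini function $f$,
\begin{equation}\label{eq:chain}
f\Big(\overline{\textstyle\bigcup\mathcal S}\Big)=\sup_{C\in\mathcal S}f(C),\qquad f\Big({\textstyle\bigcap\mathcal S}\Big)=\inf_{C\in\mathcal S}f(C).
\end{equation}
The first identity is lower semicontinuity. For the second, if $f(\bigcap\mathcal S)=s<t$, then $\{f>t\}\Subset\{f>s\}\subseteq\bigcup_{C\in\mathcal S}(X\setminus C)$, so $\{f>t\}$ misses some $C\in\mathcal S$.

The chain $\mathcal K$ has no consecutive elements $C\subsetneq C'$. Indeed, maximality would give $C'=C\cup\overline{\{y\}}$ for every $y\in C'\setminus C$. As $X$ is $T_0$, the locally closed set $C'\setminus C$ would then be a single point.

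With $f_i$ as in Lemma \ref{l:dini}$(c)$, the function $\ell(C)=\sum_i2^{-i}f_i(C)$ is strictly increasing on $\mathcal K$. By \eqref{eq:chain} it preserves suprema and infima. Its range is therefore compact and has no gaps, so it is an interval. Rescaling $\ell^{-1}$ gives an order isomorphism $F\colon[0,1]\to\mathcal K$, and the required continuity follows from \eqref{eq:chain}.
\end{proof}

\begin{proposition}\label{p:traceless}
Let $X$ be a Dini space without locally closed points, and let $N$ be an $X$-seminorm on a separable, exact \Cs-algebra $A$. For all $G$ and $\epsilon$ there is a $(G,\epsilon)$-refinement whose algebra is a finite direct sum of copies of $\RA$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:cover} with $\delta=\epsilon/2$. For $w\in W$, let $F_w(t)$ be given by Lemma \ref{l:arc} for the point $x_w$.

\emph{Claim:} There is a $\ast$-homomorphism $\phi_w\colon A\to\RA$ with $\nu_t\circ\phi_w=N_{F_w(t)}$ for all $t\in[0,1]$.

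Let $I_t$ be the kernel of $N_{F_w(t)}$. These ideals decrease with $t$, and $I_0=A$. Since $t\mapsto N_{F_w(t)}(a)$ is continuous for every $a$, the number $t(I)=\max\{t:I\subseteq I_t\}$ exists for every ideal $I$, and $I_t=\overline{\bigcup_{s>t}I_s}$ for $t<1$. Put $\Phi(I)=J_{t(I)}$. Then $\Phi(I)\subseteq J_t$ if and only if $I\subseteq I_t$, so $\Phi$ preserves suprema.

Suppose $I\Subset I'$. If $t(I)=1$, then $\Phi(I)=0\Subset\Phi(I')$. Otherwise $t(I')\leq t(I)<1$, and $I'\subseteq\overline{\bigcup_{s>t(I')}I_s}$. Hence $I\subseteq I_s$ for some $s>t(I')$. So $t(I)>t(I')$, which gives $\Phi(I)\Subset\Phi(I')$.

Thus $\Phi$ is a $Cu$-morphism. By Theorem \ref{t:KG}$(a)$ it is induced by a $\ast$-homomorphism $\phi_w$. One has $\phi_w^{-1}(J_t)=I_t$, and a \Cs-seminorm is determined by its kernel. This proves the claim.

Put $A'=\bigoplus_{w\in W}\RA$ and $\phi=\bigoplus_w\phi_w$. The claim shows that (R2) holds with no error. Choose Dini functions $g_w\colon X\to[0,1]$ which equal $1$ on $U_w$ and vanish outside $O_{x_w}$. By Lemma \ref{l:dini}$(a)$,
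\[
N'_y\big((b_w)_w\big)=\max_{w\in W}\nu_{g_w(y)}(b_w)
\]
defines an $X$-seminorm on $A'$. For $a\in G$, one has
\[
N'_y(\phi(a))=\max_{w\in W}N_{F_w(g_w(y))}(a).
\]
This is at least $M_{T(y)}(a)\geq N_y(a)-2\delta$. The term indexed by $w$ is at most $N_{x_w}(a)$, and it vanishes unless $y\in O_{x_w}$. So the maximum is at most $N_y(a)+\delta$. This proves (R1).
\end{proof}

\begin{lemma}\label{l:ah}
Let $A$ be an inductive limit of a sequence of finite direct sums of copies of $\RA$. Then $A$ is a separable, nuclear, stable, $\mathcal O_2$-stable, traceless AH$_0$-algebra.
\end{lemma}

\begin{proof}
Separability and nuclearity are clear. The algebra $A$ is $\mathcal O_2$-stable because $\mathcal O_2$-stability passes to sequential inductive limits \cite{TW}. In particular, $A$ is purely infinite and traceless \cite{KR00}.

By \cite[Theorem 3.6]{KR05}, a separable \Cs-algebra is an AH$_0$-algebra if each of its finite subsets is approximately contained in a homomorphic image of some $C_0(\Gamma\setminus\{v\},M_k)$, where $\Gamma$ is a finite graph and $v\in\Gamma$. This applies to $A$, because a finite direct sum of copies of $C_0([0,1),M_{2^k})$ has this form, with $\Gamma$ a star and $v$ its centre.

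The quotients of $A$ are therefore both stably finite and purely infinite, so none of them contains a non-zero projection. A separable, purely infinite \Cs-algebra without non-zero unital quotients is stable \cite[Theorem 4.24]{KR00}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:D}]
$(i)\Rightarrow(ii)$: Combine Propositions \ref{p:traceless} and \ref{p:limit}, starting from $A_1=0$.

$(ii)\Rightarrow(iii)$: This follows from Lemma \ref{l:ah}, since quotients of AH$_0$-algebras are stably finite.

$(iii)\Rightarrow(i)$: Suppose that $x$ is locally closed. The quotient of $A$ with primitive ideal space $\overline{\{x\}}$ is separable, exact, traceless and stably finite. Its primitive ideal space contains the compact, open set $\{x\}$. This contradicts the theorem of Gabe \cite[Corollary C]{GabeAF} stated in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:E}]
$(i)\Rightarrow(ii)$: Let $A$ be as in Theorem \ref{t:D}$(ii)$ for $X=\Prim B$. By Lemma \ref{l:ah} and Theorem \ref{t:KG}$(a)$, the order isomorphism $\mathcal I(B)\to\mathcal I(A)$ is induced by an embedding into the traceless AH$_0$-algebra $A$.

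$(ii)\Rightarrow(i)$: Apply $(iii)\Rightarrow(i)$ of Theorem \ref{t:D} to the target algebra.

Now let $B$ be nuclear, stable and $\mathcal O_2$-stable.

$(i)\Rightarrow(iii)$: With $A$ as above, Lemma \ref{l:ah} and Theorem \ref{t:KG}$(b)$ give $B\cong A$.

$(iii)\Rightarrow(iv)$: This is part of Lemma \ref{l:ah}.

$(iv)\Rightarrow(v)$: Every quotient of $B$ is stably finite and purely infinite, so it has no non-zero projection.

$(v)\Rightarrow(i)$: A locally closed point gives a non-zero, simple ideal in a quotient of $B$. This ideal is purely infinite and simple, so it contains a non-zero projection.
\end{proof}

\end{document}
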